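\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}

\title{A density theorem for compact constant mean curvature hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newenvironment{proof}{\noindent{\bf Proof :}}{\hfill$\Box$\medskip}

\newcommand{\R}{\mathbb R}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
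\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\maketitle

\section{Introduction}

Constant mean curvature hypersurfaces of $\R^{n+1}$ are abundant as long as they are not required to close up. Small pieces depend on arbitrary boundary data. Complete examples with Delaunay ends come in finite dimensional families \cite{KMP} and can be produced in many ways \cite{Kap1}, \cite{MP}, \cite{MPP}, \cite{BK}.

\medskip

Closed examples are much harder to find. In $\R^3$, H. Wente constructed tori \cite{Wen} and N. Kapouleas surfaces of all higher genera \cite{Kap2}, \cite{Kap3}. M. Jleli and F. Pacard \cite{JP} obtained surfaces with dihedral symmetry by joining the ends of special noncompact surfaces, which are required to be nondegenerate and to have regular ends. When $n\geq3$, the closed examples known to us either have cohomogeneity one, like the spheres of W.-Y. Hsiang \cite{Hsi}, or are connected sums of copies of $S^1\times S^{n-1}$, like those of M. Jleli \cite{Jle}. All these constructions start from a short list of models. They leave open which shapes and which topologies can occur in general, and F. Pacard and H. Rosenberg \cite{PR} ask what the form of a compact constant mean curvature surface can be.

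\medskip

We show that, once handles are allowed, every shape occurs. Let $M$ be {\em any} closed connected oriented immersed hypersurface of $\R^{n+1}$, $n\geq2$, and let
\[
M_k:=M\,\#\,k\,(S^1\times S^{n-1}).
\]
We prove (Theorem~\ref{th}) that {\em for all large $k$, the manifold $M_k$ has constant mean curvature immersions which are as ${\mathcal C}^1$ close to $M$ as we wish outside finitely many small discs.} No disc has to be removed from a region where $M$ already has the required mean curvature, and the hypersurfaces obtained are isolated modulo rigid motions. This has two consequences.
\begin{itemize}
\item[(a)] Every noncompact hypersurface of nonzero constant mean curvature, complete or not, is a smooth limit on compact sets of closed ones. To our knowledge this is new even in $\R^3$.
\item[(b)] Given a closed connected $n$-manifold $M$, the manifold $M_k$ has a constant mean curvature immersion in $\R^{n+1}$ for large $k$ if and only if $M$ is stably parallelizable. This applies to every orientable $3$-manifold. When $n\geq4$, every finitely presented group is a free factor of the fundamental group of a closed constant mean curvature hypersurface.
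\end{itemize}

The plan of the proof comes from \cite{JP}: we add Delaunay ends, as in the work of R. Mazzeo, F. Pacard and D. Pollack \cite{MPP}, we deform the result using the moduli space theory of R. Kusner, R. Mazzeo and D. Pollack \cite{KMP}, and we join the ends, as in the thesis of J. Ratzkin \cite{Rat}. To start from an arbitrary hypersurface, we need three new ingredients.
\begin{itemize}
\item[(i)] We add a number of ends which tends to infinity, with uniform estimates. Each end exerts a small normal force, and the density of these forces compensates the error in the mean curvature of $M$.
\item[(ii)] We prove that a few more ends make any nondegenerate hypersurface {\em regular}, in the sense that the forces of its ends can be varied freely. This property plays the role of the regularity assumed in \cite{JP}.
\item[(iii)] We complete any balanced system of small forces into a finite rigid network, along which the ends can be closed. The smallness required does not depend on the number of forces.
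\end{itemize}

The averaging in (i) is in the spirit of the homogenization of perforated domains \cite{CM} and of doubling constructions with many necks \cite{KY}. Step (ii) combines the Lagrangian structure found in \cite{KMP} with an argument about affine leaves reminiscent of \cite{HN}. The use of balanced graphs is due to N. Kapouleas \cite{Kap1}, \cite{Kap2}, and (iii) borrows from the theory of prestressed frameworks \cite{CW}. The material of \S2 and \S3 is essentially known (see \cite{MP}, \cite{KMP}, \cite{Jle}, \cite{BK}), but we prove it in the form we need.

\medskip

Throughout, $n\geq2$, $d:=n+1$, $\sigma:=|S^{n-1}|$ and $p>n$ is fixed. Hypersurfaces are immersed and carry a unit normal $\nu$. We set $A:=d\nu$ and $H:=\tr A$, and {\em CMC} means $H=n$, as for the unit sphere. The Jacobi operator $\cL:=\Delta+|A|^2$ is the linearization of $n-H$ for normal variations.

\section{Delaunay hypersurfaces}

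\subsection{Conformal parametrization}

The hypersurface of revolution $(s,\theta)\mapsto(\rho(s)\,\theta,\kappa(s))$, where $(s,\theta)\in\R\times S^{n-1}$, with normal $(\cos\vartheta\;\theta,-\sin\vartheta)$, is conformally parametrized and CMC when
\[
\rho'=\rho\sin\vartheta,\qquad \kappa'=\rho\cos\vartheta,\qquad \vartheta'=(n-1)\cos\vartheta-n\rho .
\]
The {\em weight} $\tau:=\rho^{n-1}\cos\vartheta-\rho^n$ is then constant. With $b:=\tau\rho^{1-n}$ we have
\begin{equation}\label{ode}
\cos\vartheta=\rho+b,\qquad b'=-(n-1)\,b\sin\vartheta,\qquad \vartheta'=(n-1)\,b-\rho .
\end{equation}
The principal curvatures are $1+b/\rho$, with multiplicity $n-1$, and $1-(n-1)b/\rho$.

For small $\tau\neq0$ this is the Delaunay hypersurface $D_\tau$, an unduloid if $\tau>0$ and a nodoid if $\tau<0$. The function $\rho$ is periodic. Its minimum, attained on the {\em necks}, is asymptotic to $|\tau|^{1/(n-1)}$ as $\tau\to0$. Its maximum tends to $1$, and $A>0$ where it is attained. Unless otherwise stated, $s=0$ is a neck and $\kappa(0)=0$. We denote by $P(\tau)$ the increment of $\kappa$ over one period.

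\begin{lemma}\label{period}
For small $\tau\neq0$, the function $P$ is analytic and $P'(\tau)>0$. Moreover $P(\tau)\to2$ and $\tau P'(\tau)\to0$ as $\tau\to0$.
\end{lemma}
\begin{proof}
Analyticity follows from that of the differential equation. Set $G(t):=t/\sqrt{1-t^2}$ and $\epsilon:=|\tau|^{1/(n-1)}$, and let $\pm$ be the sign of $\tau$. Then $P/2$ is the integral of $G(\rho+b)\,d\rho$ between the extreme values of $\rho$. We cut this integral at $2\epsilon$ and at $1/4$. The part $\rho\geq1/4$ is a smooth function of $\tau$ near $0$. Rescaling the differential equation by $1/\epsilon$ shows that the part $\rho\leq2\epsilon$ equals $\epsilon\,g_\pm(\epsilon)$, where $g_\pm$ is smooth and $g_\pm(0)=\pm\int_1^2G(r^{1-n})\,dr$. Hence $P\to2\int_0^1G=2$, and
\[
\frac{P'}2=\int_{2\epsilon}^{1/4}G'(\rho+b)\,\rho^{1-n}d\rho+\frac{\epsilon^{2-n}}{n-1}\Big(\int_1^2G(r^{1-n})\,dr-2G(2^{1-n})+o(1)\Big)+O(1).
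\]
If $n=2$, the first term is positive and comparable to $|\log\epsilon|$, and the others are bounded. If $n\geq3$, the first term is $\epsilon^{2-n}\big(\int_2^\infty G'(r^{1-n})\,r^{1-n}dr+o(1)\big)$, and an integration by parts gives
\[
\frac{P'}2=\frac{\epsilon^{2-n}}{n-1}\Big(\int_1^\infty G(r^{1-n})\,dr+o(1)\Big).
\]
The result follows in both cases.
\end{proof}

We write $D(x,a,\tau)$ for the image of $D_\tau$ by an isometry which sends the origin to $x$ and the vertical unit vector $\vec e$ to $a$. Its {\em force} is $F:=\tau a$. Weights never change sign in our deformations, so that $F$ will determine both $a$ and $\tau$.

\subsection{The balancing formula}

We recall this formula from \cite{KKS}. Let $\Xi$ be a Killing field and let $\varpi$ be a primitive of the closed form $\iota_\Xi\,{\rm vol}$. If $S$ is a compact hypersurface with outward conormal $\eta$, the first variation formula and Stokes' theorem give
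\[
\int_S(n-H)\ip{\Xi}{\nu}=\int_{\del S}\ip{\Xi}{\eta}+n\int_{\del S}\varpi .
\]
The contribution of a boundary component to the right hand side is its {\em flux}. For a parallel of $D(x,a,\tau)$, with $\eta$ pointing toward increasing $s$, the flux is $\sigma(\rho^{n-1}\cos\vartheta-\rho^n)\ip{\Xi(x)}{a}=\sigma\ip{\Xi(x)}{F}$. Thus, if $\Sigma$ has no boundary and has finitely many ends (possibly none), exponentially asymptotic to the halves $s\geq0$ of the $D(x_j,a_j,\tau_j)$, then
\begin{equation}\label{bal}
\int_\Sigma(n-H)\ip{\Xi}{\nu}=\sigma\sum_j\ip{\Xi(x_j)}{F_j}.
\end{equation}

\subsection{The Jacobi operator}

Set $n':=(n-2)/2$. Using (\ref{ode}), one finds that $\rho^{n'+2}\cL(\rho^{-n'}W)=L_\tau W$ on $D_\tau$, where
\[
L_\tau:=\del_s^2+\Delta_{S^{n-1}}-n'^2+U_\tau,\qquad U_\tau:=\frac{n(n+2)}4\,\rho^2+\frac{n(3n-2)}4\,b^2 .
\]
On spherical harmonics of degree $j$, this operator is $\del_s^2-(n'+j)^2+U_\tau$. The harmonics of degree $0$ and $1$ span a space of dimension $d$, and we denote by $\Pi$ the projection on those of degree $j\geq2$. Let $\cT:=W^{2-1/p,p}(S^{n-1})$, and let $\cE^k_\mu$ be the space of functions on $[0,\infty)\times S^{n-1}$ with finite norm
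\[
\|W\|_{\cE^k_\mu}:=\sup_{s\geq0}\,e^{\mu s}\,\|W\|_{W^{k,p}([s,s+1]\times S^{n-1})}.
\]

\begin{proposition}\label{lin}
Fix $\mu\in(n/2,n/2+1)$. For all small $\tau\neq0$, and for any choice of the origin of $s$, the map $W\mapsto(L_\tau W,\Pi W(0,\cdot))$ is an isomorphism from $\cE^2_\mu$ onto $\cE^0_\mu\times\Pi\cT$. Its inverse is bounded independently of $\tau$ and of this choice.
\end{proposition}
\begin{proof}
The functions $\rho$ and $b$ are uniformly bounded. As $\tau\to0$, any sequence of translates of $(\rho,b,\vartheta)$ subconverges to a solution of the same system with $b\equiv0$ or $\rho\equiv0$. Up to translation, the limit $U$ of $U_\tau$ is therefore one of
\[
0,\qquad \frac{n(n+2)}{4\cosh^2s},\qquad \frac{n(3n-2)}{4\cosh^2((n-1)s)} .
\]
In each case $\del_s^2-n^2/4+U$ has a positive solution, namely $e^{ns/2}$, $(\cosh s)^{-n/2}$ and $(\cosh((n-1)s))^{-n/(2n-2)}$. Hence $-\del_s^2+n^2/4-U\geq0$ on $\R$. Since these potentials are integrable, we also see that, for any $\epsilon>0$, there is $C_\epsilon$ such that $\int_IU_\tau\leq C_\epsilon+\epsilon|I|$ for all intervals $I$ and all small $\tau$.

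For $j=0,1$ we have $n'+j\leq n/2$. Fix $\mu'\in(n/2,\mu)$. By Gronwall's inequality and the last bound, the fundamental matrix of the corresponding ordinary differential equation is bounded by $Ce^{\mu'|s-s'|}$. Variation of constants from $+\infty$ gives the unique solution in $\cE^2_\mu$, with a uniform estimate.

It remains to treat functions with $\Pi W=W$, and we may assume that the boundary data vanish. We claim that $\sup e^{\mu s}|W|\leq C\|L_\tau W\|_{\cE^0_\mu}$ on $[0,T]\times S^{n-1}$, uniformly for $1\leq T\leq\infty$ and small $\tau$, provided that $W$ vanishes on the boundary and the left hand side is finite. If not, we translate to points where the supremum is almost attained, normalize, and pass to the limit using elliptic estimates. We obtain, for some $j\geq2$, a nonzero solution of
\[
w''=\big((n'+j)^2-U\big)\,w,\qquad |w|\leq Ce^{-\mu s},
\]
on an interval, which vanishes at any finite endpoint. Since $n'+j\geq n/2+1>\mu$, the function $w$ decays exponentially at any infinite endpoint. Multiplying by $w$ and integrating contradicts $-\del_s^2+n^2/4-U\geq0$. The claim gives uniqueness and the estimate. Existence follows by solving on $[0,T]\times S^{n-1}$ and letting $T\to\infty$.
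\end{proof}

We fix $n/2<\gamma<\beta<n/2+1$. From now on, all weights $\tau$ are nonzero and so small that Lemma~\ref{period} applies, as well as Proposition~\ref{lin} for $\mu=\gamma$ and $\mu=\beta$.

\section{Moduli space theory}

\begin{definition}
A connected hypersurface $\Sigma$ without boundary {\em has Delaunay ends} if, outside a compact set, it is the union of $N\geq1$ normal graphs, for functions in $\cE^2_\gamma$, over half Delaunay hypersurfaces $\{s\geq s_0\}\subset D(x_j,a_j,\tau_j)$. Its {\em data} are $z:=(x_j,F_j)_j\in\R^{2dN}$. A {\em block} is a CMC hypersurface with Delaunay ends.
\end{definition}

We denote by $\cD^k$, for $k=-1,0,1,2$, the space of distributions on $\Sigma$ which are locally in $W^{k,p}$ and belong to $\cE^k_\gamma$ on the ends. If $\Sigma$ is closed, $\cD^k:=W^{k,p}(\Sigma)$.

Let $\Sigma$ be a block with data $z^0$. For $z$ near $z^0$ we construct, with cutoff functions, an immersion $X_z$ of $\Sigma$ and a transverse vector field $\tilde\nu_z$, both analytic in $z$, as follows. On a compact {\em core}, which may be taken as large as we wish, they are the given immersion and its normal. Far out on the $j$-th end, they are the parametrization and the normal of $D(x_j,a_j,\tau_j)$, with $s$ rescaled so that the period of $\rho$ does not depend on $z$. We set
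\[
\cH(z,w):=n-H(X_z+w\,\tilde\nu_z),
\]
and $\Sigma$ corresponds to some $(z^0,w^0)$. Far out on the ends, $\cH$ vanishes for $w=0$ and depends on $z$ only through periodic coefficients which are analytic in $\tau_j$. Since $p>n$, it is an analytic map from a neighborhood of $(z^0,w^0)$ in $\R^{2dN}\times\cD^2$ to $\cD^0$. Its differential at $(z^0,w^0)$ is $\cL u$, where $u$ is the normal component of the variation.

These charts define the topology of the set of blocks. Far out on an end of a block, the graph function solves a linear equation close to the Jacobi equation of $D_\tau$. Proposition~\ref{lin}, used with both exponents, bounds it in $\cE^2_\beta$, together with its derivatives. Consequently, blocks converge as soon as their data converge, they converge smoothly on compact sets, and their graph functions stay bounded in $\cE^2_\gamma$.

\begin{definition}
A block is {\em nondegenerate} if $\cL:\cD^2\to\cD^0$ is injective.
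\end{definition}

The following is the result of \cite{KMP}, adapted to our setting.

\begin{proposition}\label{moduli}
For any block $\Sigma$, the operator $\cL:\cD^2\to\cD^0$ is Fredholm of index $-dN$. If $\Sigma$ is nondegenerate, then $D\cH$ is onto, the nearby blocks are nondegenerate, and their data identify them with an analytic submanifold $\Lambda\subset\R^{2dN}$ of dimension $dN$, which is Lagrangian for $\sum_j dx_j\wedge dF_j$.
\end{proposition}
\begin{proof}
Cut $\Sigma$ along a distant parallel of each end. The Dirichlet problem has index $0$ on the compact piece and, by Proposition~\ref{lin}, index $-d$ on each end. Patching parametrices shows that $\cL$ is Fredholm. Cutting does not change the index: by excision the difference is local near the cut, and it vanishes for $\Delta-1$ on a closed manifold. So $\cL$ has index $-dN$ and $D\cH$ has index $dN$.

On $D(x,a,\tau)$, a variation $(\dot x_i,\dot F_i)$ of the data generates a Jacobi field $u_i$ of at most linear growth. We claim that, on any parallel,
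\begin{equation}\label{wr}
\int(u_1\del_\eta u_2-u_2\del_\eta u_1)=\sigma\big(\ip{\dot x_1}{\dot F_2}-\ip{\dot x_2}{\dot F_1}\big).
\end{equation}
Both sides are skew symmetric and the variations induced by Killing fields form a hyperplane, so we may assume that $u_1=\ip{\Xi}{\nu}$. Differentiate the balancing formula along a deformation which is trivial for $s\leq0$ and is given by $(\dot x_2,\dot F_2)$ for $s\geq1$. By Green's formula, the left hand side of (\ref{wr}) is the derivative of $\sigma\ip{\Xi(x)}{F}$. This is the right hand side, because $\dot x_1=\Xi(x)$, $\dot F_1=(\nabla\Xi)F$ and $\nabla\Xi$ is skew symmetric.

By (\ref{wr}) and Green's formula on $\Sigma$, the projection of $\ker D\cH$ to $\R^{2dN}$ has isotropic image. If $\Sigma$ is nondegenerate, this projection is injective, so $\dim\ker D\cH\leq dN$. As the index is $dN$, equality holds and $D\cH$ is onto. We conclude by the implicit function theorem.
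\end{proof}

By (\ref{bal}), the forces of a block lie in the space ${\mathcal B}:=\{(F_j):\sum F_j=0\}$ of {\em balanced} systems.

\begin{definition}
A nondegenerate block is {\em regular} if the map $F:\Lambda\to{\mathcal B}$ is a submersion at this block. Equivalently, the kernel of its differential consists of the translations $\dot x_1=\dots=\dot x_N$.
\end{definition}

\begin{lemma}\label{affine}
On an open subset of $\Lambda$ where $F$ has constant rank, the fibers of $F$ are locally open subsets of affine subspaces.
\end{lemma}
\begin{proof}
Locally, the image of $F$ is a submanifold ${\mathcal B}'$. Since $\Lambda$ is Lagrangian, the tangent space to the fiber over $F$ is $\{(\xi,0):\xi\perp T_F{\mathcal B}'\}$. It is therefore constant along the fiber.
\end{proof}

\section{Building blocks}

In this section $\delta>0$ is a small parameter and all the ends we add have weights $0<|\tau|\leq C_0\delta^n$, where $C_0$ is fixed. Constants depend neither on $\delta$, nor on these weights, nor on the number of ends added. The symbol $o(1)$ denotes a quantity which tends to $0$ with $\delta$, with the same uniformity.

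\subsection{A Delaunay end with prescribed boundary}

Choose the origin of $s$ on $D_\tau$ so that $\rho(0)=\delta$ and $\rho'(0)<0$. Dilate the half $s\geq0$ by $1/\delta$, and translate it vertically so that it is bounded by the boundary of the unit ball $B$ of $\R^n\times\{0\}$. We obtain a hypersurface $E$ of mean curvature $n\delta$ and radius $r:=\rho/\delta\geq e^{-s}$. On bounded intervals of $s$ we have $\cos\vartheta=O(\delta)$. There $r\to e^{-s}$, and $E$ is the graph, with upward normal, of a function which is $O(\delta)$ with its derivatives. The height of the first neck is bounded, as the integral in the proof of Lemma~\ref{period} shows.

For $h\in\cT$, let $\bar h$ be its mean value, $[h]:=\|h-\bar h\|_\cT$, and let $\hat h$ be its harmonic extension to $B$. Fix a radial cutoff function $\chi$ which vanishes for $|y|\leq1/2$ and equals $1$ for $|y|\geq3/4$.

\begin{lemma}\label{end}
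There is $\epsilon_0>0$ such that, for $\delta$ small and $[h]\leq\epsilon_0$, there is a hypersurface $E(h)$ of mean curvature $n\delta$, depending smoothly on $h$ and continuously on $\tau$, with the following properties. Near its boundary, it is the graph over $\{1/2\leq|y|\leq1\}$ of a function $g(h)$ equal to $h$ on $\del B$. Further on, it is a normal graph, for a function in $\cE^2_\beta$, over a rigidly moved copy of $E$. The first neck of this copy is centered on the vertical axis, at height $\bar h+O(1)$, and its direction $a(h)$ satisfies $|a(h)-\vec e\,|\leq C[h]$. Moreover, if we define on $B$
\[
\tilde g(h):=\hat h+\chi\,(g(h)-\hat h),\qquad \cS(h):=n\delta+\dv\frac{\nabla\tilde g(h)}{\sqrt{1+|\nabla\tilde g(h)|^2}},
\]
then:
\begin{itemize}
\item[(i)] $\|\cS(0)\|_{L^\infty}\leq C\delta$ and $\|D\cS(h)\dot h\|_{L^p}\leq(o(1)+C[h])\,[\dot h]$.
\item[(ii)] $\int_B\cS(0)=-\sigma\tau\delta^{1-n}$ and $|\int_BD\cS(h)\dot h|\leq C\delta\,[h]\,[\dot h]$.
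\item[(iii)] Assume that $h$ is smooth. Let $u\in\cE^2_\gamma$ be a Jacobi field on $E(h)$, and let $\dot h$ be the boundary value of $u/\ip{\nu}{\vec e\,}$. Then $u/\ip{\nu}{\vec e\,}=Dg(h)\dot h$ on the annulus, and the mean value of $\dot h$ is bounded by $C[\dot h]$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\zeta\in\R^n\times\R$ parametrize the rigid motions which consist of a small tilt about the center of the first neck, followed by a vertical translation. We parametrize the image of $E$ (slightly extended or truncated) by a map $X_\zeta$, and choose a transverse field $\tilde\nu_\zeta$, as follows. For $s\geq2$ they are the images of the standard parametrization and of the normal. For $s\leq1$ the horizontal projection of $X_\zeta$ is $r\theta$, and $\tilde\nu_\zeta=\vec e$. In between we interpolate. For the hypersurface $X_\zeta+r^{-n'}W\tilde\nu_\zeta$, set
\[
\cG(\zeta,W):=\big(r^{n'+2}(n\delta-H),\ \mbox{height of the boundary}\big)\in\cE^0_\beta\times\cT .
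\]

The pieces $[s,s+1]\times S^{n-1}$ of $E$, dilated by $1/r(s)$, have uniformly bounded geometry. So the first component of $\cG$ is $r^{n/2}$ times a quasilinear expression in $r^{-n/2}W$, which vanishes for $W=0$ and has uniformly smooth coefficients. Since $r^{-n/2}e^{-\beta s}\leq1$, the map $\cG$ is uniformly bounded in ${\mathcal C}^2$ on a fixed ball of $\R^d\times\cE^2_\beta$. Up to $o(1)$, its differential at the origin is
\[
(\dot\zeta,\dot W)\longmapsto\big(L_\tau\dot W,\ \ell_{\dot\zeta}+\dot W(0,\cdot)\big),
\]
where $\dot\zeta\mapsto\ell_{\dot\zeta}$ is a fixed isomorphism onto the affine functions. This is uniformly invertible by Proposition~\ref{lin}. The inverse function theorem solves $\cG(\zeta,W)=(0,h)$ for $\|h\|_\cT\leq\epsilon_0$, with uniform ${\mathcal C}^2$ bounds in $h$. The solution commutes with vertical translations, which defines $E(h)$ whenever $[h]\leq\epsilon_0$.

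On the same ball, $D\cG$ is also close to the above operator when $\beta$ is replaced by $\gamma$. This has two consequences. First, the difference of the solutions for two nearby weights is bounded in $\R^d\times\cE^2_\gamma$ by the error which one of them makes in the equation of the other. This error tends to $0$ in $\cE^0_\gamma\times\cT$ because $\beta>\gamma$, which gives continuity in $\tau$. Second, the field $u$ of (iii) defines a solution $(0,\dot W)$ of $D\cG=(0,\dot h)$, which must be the derivative of our solution in the direction $\dot h$. Proposition~\ref{lin} bounds $\dot W$, and hence $\dot h$, by $C\|\Pi\dot h\|_\cT$. This proves (iii).

We now show that $Dg(0)$ is within $o(1)$ of harmonic extension, as an operator from $\cT$ to $W^{2,p}$ of the annulus. For affine boundary data this is clear. If $h=\Pi h$, then $\hat h=O(|y|^2)$. The function $r^{n'}\hat h(r\theta)$, cut off between $s=T$ and $s=T+1$, solves the linearized problem up to an error of norm at most $(o(1)+Ce^{-(n/2+1-\beta)T})\|h\|_\cT$. It suffices to let $\delta\to0$ and then $T\to\infty$. Thus $D\tilde g(h)\dot h$ differs from a harmonic function by at most $(o(1)+C[h])[\dot h]$ in $W^{2,p}(B)$. Since $\|\tilde g(0)\|_{{\mathcal C}^2}\leq C\delta$ and $\|\nabla\tilde g(h)\|_{W^{1,p}}\leq C(\delta+[h])$, we obtain (i).

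Finally, the graph of $\tilde g(h)$ agrees with $E(h)$ near their common boundary. The balancing formula for $\Xi=\vec e$, applied to both, gives
\[
\int_B\cS(h)=-\sigma\tau\delta^{1-n}\ip{a(h)}{\vec e\,}.
\]
As $|Da(h)\dot h|\leq C[\dot h]$ and $Da(h)\dot h\perp a(h)$, this proves (ii).
\end{proof}

\subsection{Adding many ends}

Let $\Sigma$ be a smooth hypersurface of arbitrary mean curvature, which either is closed or has Delaunay ends whose graph functions have all their derivatives in $\cE^2_\gamma$. The estimates below are uniform when $\Sigma$ varies in a compact smooth family. We are given points $q_j$ in a fixed compact subset of $\Sigma$, at intrinsic distance at least $10\delta$ from each other, and weights $0<|\tau_j|\leq C_0\delta^n$.

Near $q_j$, the hypersurface is the graph of a function $O(|y|^2)$ over its tangent plane. We multiply this function by a cutoff function of $y/\delta$ which vanishes for $|y|\leq2\delta$ and equals $1$ for $|y|\geq3\delta$. The new hypersurface $\Sigma^\delta$ contains flat discs $B_j:=\{|y|\leq\delta\}$. We identify it with $\Sigma$ using the coordinates $y$. The two metrics differ by $O(\delta)$ in ${\mathcal C}^1$, and $|A|+\delta|\nabla A|\leq C$ on $\Sigma^\delta$.

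Let $H(v)$ be the mean curvature of the normal graph of $v$ over $\Sigma^\delta$. The operator $\cM(v):=\det(I+vA)\,(n-H(v))$ has the divergence form
\[
\cM(v)=\dv\big(\del_\xi J(v,\nabla v)\big)-\del_vJ(v,\nabla v),
\]
where $J$ is the integrand of area minus $n$ times volume:
\[
J(v,\xi):=\det(I+vA)\sqrt{1+|(I+vA)^{-1}\xi|^2}-n\int_0^v\det(I+tA)\,dt .
\]
We have $D\cM(0)=\Delta_{\Sigma^\delta}+V_\delta$, where $V_\delta:=|A|^2+H(n-H)$ is computed on $\Sigma^\delta$ and is uniformly bounded. We set $h_j(\theta):=\delta^{-1}v(\delta\theta)$ in the coordinates at $q_j$, and
\[
\cF(v):=\cM(v)-\sum_j\delta^{-1}\,\cS(h_j)(y/\delta)\,{\bf 1}_{B_j},
\]
where the $j$-th term is computed with the weight $\tau_j$.

Assume that $\cF(v)=0$ on $B_j$. Then $v$ and $\delta\,\tilde g(h_j)(y/\delta)$ have the same boundary values, and their graphs have the same mean curvature. They coincide, by the monotonicity of the mean curvature operator. We can therefore replace the graph of $v$ over each $B_j$ by $\delta E(h_j)$, and we obtain a hypersurface $\Sigma[v]$ of class $W^{2,p}$ with Delaunay ends. If $\cF(v)=0$ everywhere, then $\Sigma[v]$ is a block, and it is smooth by elliptic regularity.

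The term $\cF(0)$ will be small only in a weak sense. For this reason we work in the spaces $\cX$ and $\cY$, which are $\cD^2$ and $\cD^0$ with the norms
\[
\|v\|_\cX:=\|v\|_{\cD^1}+\delta\|v\|_{\cD^2},\qquad \|f\|_\cY:=\|f\|_{\cD^{-1}}+\delta\|f\|_{\cD^0}.
\]
The Sobolev, Poincar\'e and trace inequalities on balls of radius $\delta$ give
\begin{equation}\label{sob}
\|v\|_{{\mathcal C}^1}\leq C\delta^{-n/p}\|v\|_\cX,\qquad \sum_j\delta^n[h_j]^p\leq C\|v\|_\cX^p .
\end{equation}
Suppose that $f$ is supported in disjoint sets $Q_j$, each contained in the ball of radius $C\delta$ about $q_j$. Applying the Poincar\'e inequality to a test function on these balls, we get
\begin{equation}\label{poin}
\|f\|_\cY\leq C\delta\|f\|_{L^p}+C\Big(\sum_j\delta^n\,\Big|\delta^{-n}\!\int_{Q_j}f\,\Big|^p\Big)^{1/p}.
\end{equation}

\begin{lemma}\label{many}
Fix $C_1>0$ and assume that $\|v\|_\cX\leq C_1\delta$. Then, for $\delta$ small:
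\begin{itemize}
\item[(i)] $\big\|\cF(0)-(n-H_\Sigma)-\sigma\sum_j\tau_j{\bf 1}_{B_j}/|B_j|\,\big\|_\cY\leq C\delta$.
\item[(ii)] $D\cF(v)-(\Delta_\Sigma+V_\delta)$ has norm $o(1)$ from $\cX$ to $\cY$.
\item[(iii)] If $\cF(v)=0$ and $\Sigma[v]$ is degenerate, there is $\dot v\in\ker D\cF(v)$ with $\|\dot v\|_\cX=1$ and $\max_j|\dot v(q_j)|\leq C\delta^{1-n/p}$.
\end{itemize}
\end{lemma}
\begin{proof}
In the coordinates at $q_j$, the function $H_{\Sigma^\delta}-H_\Sigma$ is bounded, and it is the divergence of a vector field of size $O(\delta)$ supported in $|y|\leq3\delta$. Its norm in $\cY$ is thus $O(\delta)$. The function $\delta^{-1}\cS(0)(y/\delta)$ is bounded and has integral $-\sigma\tau_j$ over $B_j$. So (i) follows from (\ref{poin}).

The derivatives of $J$ with respect to $(v,\xi)$ are bounded, and their first derivatives along $\Sigma$ are $O(1/\delta)$. Hence $(D\cM(v)-D\cM(0))\dot v=\dv G_1+G_0$, where the $G_i$ are linear in $(\dot v,\nabla\dot v)$. Their coefficients are $O(\|v\|_{{\mathcal C}^1})$, with gradients $O(\delta^{-1}\|v\|_{{\mathcal C}^1}+|\nabla^2v|)$. By (\ref{sob}),
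\[
\|(D\cM(v)-D\cM(0))\dot v\|_\cY\leq C\delta^{-n/p}\,\|v\|_\cX\,\|\dot v\|_\cX=o(1)\,\|\dot v\|_\cX .
\]
The operator $\Delta_{\Sigma^\delta}-\Delta_\Sigma$ has norm $O(\delta)$. Also $[h_j]=o(1)$ by (\ref{sob}). By (\ref{poin}) and Lemma~\ref{end}~(i), (ii), the differential of the sum in $\cF$ is then bounded in $\cY$ by $o(1)\big(\sum\delta^n[\dot h_j]^p\big)^{1/p}\leq o(1)\|\dot v\|_\cX$. This proves (ii).

Let $u\in\cD^2$ be a nonzero Jacobi field on $\Sigma[v]$. Define $\dot v:=u/\ip{\nu}{\nu_{\Sigma^\delta}}$ outside the discs and $\dot v:=\delta\,(D\tilde g(h_j)\dot h_j)(y/\delta)$ in $B_j$. By Lemma~\ref{end}~(iii), the two expressions agree in a collar of $\del B_j$, so that $\dot v\in\cX$ and $D\cF(v)\dot v=0$. By unique continuation, $\dot v\neq0$. The mean value of $\dot v$ on $\del B_j$ is bounded by $C\delta[\dot h_j]\leq C\delta^{1-n/p}\|\dot v\|_\cX$, and Morrey's inequality gives the same bound for its oscillation on $B_j$.
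\end{proof}

The equations below are solved by the contraction mapping principle. Their solutions depend continuously on the weights and on the points $q_j$. For the latter, one pulls back by diffeomorphisms which identify the coordinates $y$ near these points.

\subsection{Type-1 blocks}

These blocks follow a given closed hypersurface.

\begin{proposition}\label{type1}
Let $\Sigma$ be a closed connected hypersurface on which $f:=H-n$ does not vanish identically, and let $\eps>0$. There is a sequence $\delta\to0$ and there are nondegenerate blocks $\Sigma[v]$ with $\|v\|_\cX=O(\delta)$ and $\max|\tau_j|=O(\delta^n)$. The discs $B_j$ lie within distance $O(\delta)$ of the support of $f$, and their total volume is less than $\eps$.
\end{proposition}
\begin{proof}
Take a maximal set of points $q_j$ at mutual distance at least $c_0\delta$, and let $Q_j\supset B_j$ be their Voronoi cells. The total volume of the discs is $O(c_0^{-n})$, and we fix $c_0\geq10$ so that it is less than $\eps$. We add an end only at those points for which $\int_{Q_j}f\neq0$. This defines $\Sigma^\delta$.

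Along a sequence $\delta\to0$, the potentials $V_\delta$ converge weakly-$*$ to some $V\in L^\infty$. Let $\cN$ be the kernel of $\Delta+V$, and let $O$ be an open ball of $\Sigma$ on whose closure $f\neq0$. By unique continuation \cite{Aro}, no nonzero element of $\cN$ vanishes on $O$. So there is a space ${\mathcal Z}\subset{\mathcal C}^\infty_c(O)$ which the $L^2$ product puts in duality with $\cN$.

We claim that the map
\begin{equation}\label{iso}
(\cX\cap\cN^\perp)\times{\mathcal Z}\longrightarrow\cY,\qquad (v,\psi')\longmapsto(\Delta+V_\delta)v-\psi',
\end{equation}
which has index $0$, has a uniformly bounded inverse for small $\delta$ in our sequence. Otherwise, there are pairs of norm $1$ whose images tend to $0$. Along a subsequence, $\psi'$ converges, and $v$ converges weakly in $W^{1,p}$ and uniformly. The limits satisfy $(\Delta+V)v=\psi'$, hence $\psi'=0$ and then $v=0$. This contradicts the elliptic estimate
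\begin{equation}\label{ell}
\|v\|_\cX\leq C\big(\|(\Delta+V_\delta)v\|_\cY+\|v\|_{L^p}\big).
\end{equation}

For $\psi$ in a small fixed ball of ${\mathcal Z}$, we choose the weights
\[
\tau_j:=\frac1\sigma\int_{Q_j}(f+\psi).
\]
They are $O(\delta^n)$ and, by the choice of $O$, they are nonzero exactly at the points we have retained. Lemma~\ref{many}~(i) and (\ref{poin}), the latter applied with all the cells, give $\|\cF(0)-\psi\|_\cY\leq C\delta$. By Lemma~\ref{many}~(ii) and the claim, we can solve
\[
\cF(v)=\psi+\psi',\qquad \|v\|_\cX+|\psi'|\leq C_1\delta,
\]
where $C_1$ does not depend on $\psi$, and $\psi'$ depends continuously on $\psi$. By Brouwer's theorem, the map $\psi\mapsto-\psi'$ has a fixed point in the ball $|\psi|\leq C_1\delta$. For this value, $\cF(v)=0$.

Suppose that these blocks are degenerate along a subsequence, and take $\dot v$ as in Lemma~\ref{many}~(iii). Then $(\Delta+V_\delta)\dot v\to0$ in $\cY$. As above, $\dot v$ subconverges uniformly to an element of $\cN$, which is nonzero by (\ref{ell}). This element vanishes on $O$, where the retained points become dense. This is a contradiction.
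\end{proof}

\subsection{Type-2 blocks}

We say that a block has {\em type 2} if it is diffeomorphic to a sphere in which finitely many discs have been replaced by half cylinders, in the standard way. For these blocks, we can prescribe the forces.

\begin{proposition}\label{type2}
Let ${\mathcal A}$ be a compact set of $N$-tuples of pairwise distinct unit vectors which span $\R^d$. There is $\tau_{\mathcal A}>0$ such that every balanced system $(\tau_ja_j)$ with $(a_j)\in{\mathcal A}$ and $0<|\tau_j|<\tau_{\mathcal A}$ is a limit of force systems of regular blocks of type 2, with weights of the same signs.
\end{proposition}
\begin{proof}
We take $\Sigma=S^n$, $(q_j)$ in a small compact neighborhood of ${\mathcal A}$, and $0<|\tau_j|<\delta^n$. Now $V_\delta\to n$ in $L^p$, the space $\cN$ consists of the linear functions, and $\|\cF(0)\|_\cY=O(\delta)$. We use (\ref{iso}), taking for ${\mathcal Z}$ the linear functions multiplied by the indicator function of $S^n-\bigcup B_j$. We find $v\perp\cN$ and $\omega\in\R^d$, of size $O(\delta)$ and continuous in $(q,\tau)$, such that $\cF(v)=0$ on the discs and $\cF(v)=\ip{\omega}{x}$ outside. For $\Sigma[v]$, formula (\ref{bal}) reads
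\[
\Big(\frac{|S^n|}{d}\,I+o(1)\Big)\,\omega=\sigma\sum_jF_j .
\]
So $\Sigma[v]$ is a block as soon as its forces are balanced. It is then nondegenerate for $\delta$ small, since otherwise Lemma~\ref{many}~(iii) would produce in the limit a nonzero linear function which vanishes on a spanning set.

The direction of the $j$-th end is $q_j+o(1)$. Fix $\delta$ small and set $\tau_{\mathcal A}:=\delta^n$. By Brouwer's theorem, for any given weights, we can choose $q$ so that the directions take any prescribed value in a fixed neighborhood of ${\mathcal A}$. Hence all balanced systems near the given one are realized by nondegenerate blocks of type 2. These blocks depend continuously on $(q,\tau)$, so they are contained in countably many of the manifolds $\Lambda$ of Proposition~\ref{moduli}. We conclude by Sard's theorem.
\end{proof}

\subsection{Regular blocks}

The ends of a type-1 block interact strongly, and we do not know whether such a block is regular. The next result makes this irrelevant.

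\begin{proposition}\label{reg}
Let $\Sigma$ be a nondegenerate block, and let $O\subset\Sigma$ be a nonempty relatively compact open set on which $A>0$. There are regular blocks, obtained by adding finitely many ends at points of $O$, whose end directions span $\R^d$. The new weights are as small as we wish. The data of the old ends are as close as we wish to those of $\Sigma$, and so is the immersion, in the smooth topology on compact subsets of $\Sigma-\overline O$.
\end{proposition}
\begin{proof}
Write $\Sigma_\lambda$ for the block with data $\lambda\in\Lambda$, and $w_\lambda$ for the corresponding function in the chart of \S3. After a small deformation, we may assume that $F$ has constant rank near the point $\lambda^0=(x,F)$ which represents $\Sigma$. After shrinking $O$ and $\Lambda$, the set $O$ is a disc in the core, on which every $\Sigma_\lambda$ has $A>0$ and has an injective Gauss map.

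\medskip

\noindent{\em Step 1: the points.} Let $\xi\neq0$ be such that $(\xi,0)\in T_{\lambda^0}\Lambda$ and $\sum\xi_j=0$. By Lemma~\ref{affine}, $(x+t\xi,F)\in\Lambda$ for small $t$. Let $\phi_t$ be the support function of the piece $O$ of this block, defined on a fixed connected open set $O'\subset S^n$. Then $R_t:=\nabla^2\phi_t+\phi_tI$ is the inverse of the shape operator, so that $\tr R_t^{-1}=n$. Differentiating twice at $t=0$, we get
\[
\tr\big(R^{-1}\ddot RR^{-1}\big)=2\tr\big(R^{-1}\dot RR^{-1}\dot RR^{-1}\big).
\]

Suppose that $\ddot\phi\equiv0$ on $O'$. Since $R>0$, this forces $\dot R=0$, so $\dot\phi=\ip{c}{\cdot\,}$ for some $c\in\R^d$. But $\dot\phi$ is the normal velocity of the family. By unique continuation, this velocity equals $\ip{c}{\nu}$ on all of $\Sigma$. Then $\xi_j=c$ for every $j$, which is impossible.

By compactness of the set of such $\xi$ with $|\xi|=1$, there are distinct vectors $a_1,\dots,a_m\in O'$ such that, for every $\xi$ as above, $\ddot\phi(a_i)\neq0$ for some $i$. Adding a few vectors, we may assume that they span $\R^d$. Let $q_i^0\in O$ be the point where the normal is $a_i$.

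\medskip

\noindent{\em Step 2: a family of blocks.} Let $Z$ be a complement of $T_{\lambda^0}\Lambda$ in $\R^{2dN}$. Let $(\lambda,q)$ vary in a small open ball about $(\lambda^0,q^0)$, independent of $\delta$, and let $\tau\in(0,\delta^n)^m$. For small $z\in Z$ we apply \S4.2 to the hypersurface $X_{\lambda+z}+w_\lambda\tilde\nu_{\lambda+z}$, which coincides with $\Sigma_\lambda$ on the core. We obtain an operator $\cF(z,v)$, with $\|\cF(0,0)\|_\cY=O(\delta)$.

The flattening now affects a set of volume $O(\delta^n)$. By Lemma~\ref{many}~(ii), for $|z|+\|v\|_\cX\leq C_1\delta$, the differential of $\cF$ is therefore within $o(1)$ of
\[
(\dot z,\dot v)\longmapsto D_z\cH(\lambda,w_\lambda)\,\dot z+\cL_{\Sigma_\lambda}\dot v .
\]
By Proposition~\ref{moduli}, this is an isomorphism from $Z\times\cD^2$ onto $\cD^0$. By elliptic regularity it is also one from $Z\times\cD^1$ onto $\cD^{-1}$. Its inverse is thus uniformly bounded from $\cY$ to $Z\times\cX$, and we can solve $\cF(z,v)=0$ with $|z|+\|v\|_\cX=O(\delta)$. We get a continuous family of blocks with $N+m$ ends, parametrized by $(\lambda,q,\tau)$. They are nondegenerate by Lemma~\ref{many}~(iii), since $D_v\cF$ is injective.

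As $\delta\to0$, the data $\lambda+z$ of the old ends tend to $\lambda$. The marked point of the $i$-th new end, for which we take the center of its first neck, tends to $q_i\in\Sigma_\lambda$, and its direction tends to the normal at this point. These limits are uniform in the parameters. Moreover, $(\lambda,q)$ is a Lipschitz function of the data, with a constant independent of $\delta$. Indeed, $\lambda$ is the projection of $\lambda+z$ to $\Lambda$ along $Z$, and $q_i$ is the orthogonal projection of the $i$-th new marked point to $O\subset\Sigma_\lambda$.

In particular our family is injective. It has $d(N+m)$ parameters. By invariance of domain, it is locally a parametrization of the analytic Lagrangian manifold of Proposition~\ref{moduli}.

\medskip

\noindent{\em Step 3: some member is regular.} Suppose that, for a sequence $\delta\to0$, no member of the family is regular. Choose members near which the force map has constant rank, with $(\lambda,q)\to(\lambda^0,q^0)$. By Lemma~\ref{affine}, through each of them passes a segment of data along which all forces are constant, while the marked points move with a constant velocity $\xi^\delta\in(\R^d)^{N+m}$ of norm $1$ and of sum $0$.

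An analytic submanifold which contains a segment together with its endpoint contains a longer segment. Our segments can therefore be continued within the family until $(\lambda,q)$ reaches the boundary of the ball, the weights being constant. By the Lipschitz bound, they are defined for $|t|\leq t_0$, where $t_0>0$ does not depend on $\delta$.

Let $(\xi,\xi')$ be a limit of $\xi^\delta$, where $\xi$ corresponds to the old ends. For $|t|\leq t_0$, the block with data $(x+t\xi,F)\in\Lambda$ has normal $a_i$ at the point $q_i^0+t\xi_i'$ of its piece $O$. Its support function at each $a_i$ is thus an affine function of $t$. Subtracting a translation from $\xi$ preserves this property, so Step 1 shows that all the $\xi_j$ are equal to some $c$. These blocks are then the translates $\Sigma+tc$, and $\xi_i'=c$ as well. This is impossible for a vector of norm $1$ and of sum $0$.

So the family contains a regular block for every small $\delta$. The ball of parameters can be taken arbitrarily small, and the convergence away from $\overline O$ is smooth by elliptic regularity.
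\end{proof}

\section{The construction}

\subsection{A rigid network}

A {\em framework} is a finite connected simple graph whose vertices $\alpha$ have positions $y_\alpha\in\R^d$, adjacent vertices having distinct positions. For an edge $e$ at $\alpha$, let $a_{\alpha,e}$ be the unit vector which points from $y_\alpha$ along $e$, and let $\ell_e$ be the length of $e$. A {\em network} is a framework with weights $\tau_e\neq0$ such that the forces $F_{\alpha,e}:=\tau_ea_{\alpha,e}$ are balanced at each vertex.

Let $\cK$ be the space of the vectors $(\Xi(y_\alpha))_\alpha$, where $\Xi$ is a Killing field. We orient each edge $e$, say from $\alpha$ to $\alpha'$, and write $a_e:=a_{\alpha,e}$, $F_e:=F_{\alpha,e}$ and $\dot y_e:=\dot y_{\alpha'}-\dot y_\alpha$. A framework is {\em rigid} if the conditions $\ip{\dot y_e}{a_e}=0$ imply $\dot y\in\cK$. By duality, this means that every {\em load} $(G_\alpha)\in\cK^\perp$ can be {\em resolved}, that is, written as $G_\alpha=\sum_et_ea_{\alpha,e}$.

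We use three elementary facts. A complete graph whose vertices affinely span $\R^d$ is rigid. The union of two rigid frameworks whose common vertices affinely span $\R^d$ is rigid. Adding a vertex whose edge directions span $\R^d$ preserves rigidity.

Finally, we associate with a network the quadratic form
\[
\cQ(\dot y):=\sum_e\frac1{\ell_e}\Big(\frac{P(\tau_e)}{P'(\tau_e)}\ip{\dot y_e}{a_e}^2+\tau_e\big(|\dot y_e|^2-\ip{\dot y_e}{a_e}^2\big)\Big).
\]

\begin{proposition}\label{net}
There is $\tau_0>0$, depending only on $n$, with the following property. Let $\Sigma$ be a regular block whose weights satisfy $|\tau_j|\leq\tau_0$ and whose end directions $a_j$ span $\R^d$. For every large enough $k$, there is a network with $k$ independent cycles, whose vertices affinely span $\R^d$, such that:
\begin{itemize}
\item[(i)] At each vertex $\alpha$, the $(a_{\alpha,e},\tau_e)$ are the directions and weights of the ends of a regular block $\Sigma_\alpha$.
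\item[(ii)] One of these blocks, $\Sigma_o$, is as close to $\Sigma$ as we wish. The others have type 2.
\item[(iii)] The form $\cQ$ is nondegenerate on $\cK^\perp$.
\end{itemize}
\end{proposition}
\begin{proof}
By the Steinitz lemma \cite{GS}, vectors of $\R^d$ of norm at most $\tau_0$ and of sum $0$ can be ordered so that all partial sums have norm at most $d\tau_0$. We order the forces $F_1,\dots,F_N$ of $\Sigma$ in this way, and set $S_j:=F_1+\dots+F_j$.

\medskip

\noindent{\em The framework.} Fix three sets of $d+2$ points of $\R^d$ with the following property: if any point of the closed unit ball is added to their union, then any $d+1$ of the points are affinely independent. It suffices to take points in general position with the origin, and to dilate. For $1\leq j\leq N$, let $W_j$ be a group of $d+2$ vertices, placed on one of the three sets according to $j$ modulo $3$. Join any two vertices of $W_j\cup W_{j+1}$. Place a vertex $o$ at the origin and a vertex $\alpha_j$ at $a_j$. Join $\alpha_j$ to $o$ and to $d+1$ vertices of $W_j$, omitting one whose direction, seen from $\alpha_j$, is closest to $-a_j$.

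To adjust the number of cycles, we continue the chain with $l$ more groups. To each of these we attach a new vertex, placed at the origin, by $d+1$ or $d+2$ edges. This adds any number of cycles between $lc$ and $lc+l$, where $c$ depends only on $d$. So all large values of $k$ are attained.

At the vertices other than $o$, the number of edges is bounded, and their directions are distinct, span $\R^d$, and range over compact sets of such tuples which depend only on $n$. By the three facts above, the framework is rigid, and it remains rigid when any vertex other than $o$ is deleted. Here we use that the $a_j$ still span $\R^d$ when one of them is omitted, because $\sum\tau_ja_j=0$.

\medskip

\noindent{\em The weights.} The edge from $o$ to $\alpha_j$ receives the weight $\tau_j$. The other edges have to resolve the load $\sum_jG^j$, where $G^j$ equals $F_j$ at $\alpha_j$ and vanishes elsewhere. For $S\in\R^d$, let $\Gamma_j(S)$ be the load which distributes $S$ over $d+1$ fixed vertices of $W_j$, according to the barycentric coordinates of the origin. Since $S_N=0$,
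\[
\sum_{j=1}^NG^j=\sum_{j=1}^N\big(G^j-\Gamma_j(F_j)\big)+\sum_{j=1}^{N-1}\big(\Gamma_j(S_j)-\Gamma_{j+1}(S_j)\big).
\]
Each term on the right has size $O(\tau_0)$ and is orthogonal to $\cK$, since $F_j$ is parallel to $a_j$. We resolve it within the rigid subframework spanned by $W_j\cup\{\alpha_j\}$, or by $W_j\cup W_{j+1}$. These subframeworks range over a compact family, and each edge belongs to at most three of them. All the weights are therefore bounded by $C(n)\,\tau_0$.

Some of these weights may vanish. However, each edge not at $o$ lies in a complete subgraph on $d+2$ points $y_i$ in general position. Let $\sum c_iy_i=0$, with $\sum c_i=0$, be their affine dependence. The weights $c_ic_{i'}|y_i-y_{i'}|$ are all nonzero and are balanced. Adding a small generic combination of such systems, we obtain a network. We choose $\tau_0$ so small that Proposition~\ref{type2} applies at every vertex $\alpha\neq o$, for this network and for all nearby ones.

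\medskip

\noindent{\em Conditions (i) and (ii).} Let $\alpha\neq o$. We claim that any balanced system close to the forces at $\alpha$ occurs at $\alpha$ in a nearby network. Indeed, move the neighbors of $\alpha$ and change the weights of its edges so as to produce this system. The resultants at the other vertices form a small load, which is orthogonal to the Killing fields, as is the resultant of any system of weights. We cancel it within the rigid framework obtained by deleting $\alpha$.

The force systems of regular blocks form an open set. By the claim and Proposition~\ref{type2}, we can thus obtain (i) at the vertices $\alpha\neq o$ one after the other, by arbitrarily small perturbations. Since $\Sigma$ is regular, the perturbed forces at $o$ are those of a regular block close to $\Sigma$.

\medskip

\noindent{\em Condition (iii).} Multiply all the weights by $t\in(0,1]$, and let $\cQ_t$ be the corresponding form. By Lemma~\ref{period},
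\[
\frac{P(t\tau_e)}{t\,P'(t\tau_e)}\longrightarrow+\infty\qquad\mbox{as } t\to0 .
\]
By rigidity, $\cQ_t/t$ is then positive definite on $\cK^\perp$ for small $t$. The determinant of $\cQ_t$ on $\cK^\perp$ is analytic in $t$, so it is nonzero for values of $t$ arbitrarily close to $1$. For these values, (i) and (ii) still hold.
\end{proof}

\subsection{Connection of the ends}

We fix such a network, with positions $y^0$ and forces $F^0$, and its blocks $\Sigma_\alpha$. From now on, constants may depend on them. For each block we use the chart of \S3, with variables $x_\alpha=(x_{\alpha,e})_e$, $(F_{\alpha,e})_e$ and $w_\alpha$. We always take $F_{\alpha,e}=F_e=-F_{\alpha',e}$, and we use the same angular coordinate on the two ends which correspond to $e$. The operator of \S3 is denoted by $\cH_\alpha(x_\alpha,F,w_\alpha)$, and $\Sigma_\alpha$ corresponds to $(x^0_\alpha,F^0,w^0_\alpha)$.

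Given a large number $R$, we set
\[
\mu_e:=\ell_e/P(\tau_e^0),\qquad m_e:=\lfloor R\mu_e\rfloor,\qquad \Phi_e(F_e):=P(\tau_e)\,a_e\quad\mbox{for } F_e=\tau_ea_e .
\]
We translate the hypersurface with parameters $(x_\alpha,F,w_\alpha)$ by $Ry_\alpha$, where $y$ is close to $y^0$. Assume that, for each edge $e$ from $\alpha$ to $\alpha'$,
\begin{equation}\label{match}
(Ry_{\alpha'}+x_{\alpha',e})-(Ry_\alpha+x_{\alpha,e})=m_e\,\Phi_e(F_e).
\end{equation}
The two ends which correspond to $e$ are then graphs over the same Delaunay hypersurface. Their coordinates are related by $s+s'=T_e$, where $T_e$ is $m_e$ times the period in $s$.

Let $\chi_\alpha$ be a cutoff function on $\Sigma_\alpha$ which equals $1$ on the core and, on the end $e$, equals $1$ for $s\leq3T_e/4$ and $0$ for $s\geq3T_e/4+1$. We replace the two ends by the normal graph of $\chi_\alpha w_\alpha+\chi_{\alpha'}w_{\alpha'}$ over the Delaunay piece between the two blocks. Doing this for every edge, we obtain a closed connected oriented hypersurface $S_R$.

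\subsection{The mean curvature of the connected hypersurface}

\begin{lemma}\label{err}
There are smooth maps $\cR_\alpha(F,w)\in\cD^0(\Sigma_\alpha)$, defined on a fixed neighborhood of $(F^0,w^0)$, which tend to $0$ in ${\mathcal C}^1$ as $R\to\infty$, and such that, whenever (\ref{match}) holds,
\[
n-H_{S_R}=\sum_\alpha\chi_\alpha\,\big(\cH_\alpha(x_\alpha,F,w_\alpha)+\cR_\alpha(F,w)\big).
\]
\end{lemma}
\begin{proof}
Let $\cH_e(w)$ be the value of $n-H$ for the normal graph of $w$ over the Delaunay piece of $e$. This operator depends only on $\tau_e$, and $\cH_e(0)=0$. We define $\cR_\alpha$ to be
\[
\cH_e(w_\alpha+\chi_{\alpha'}w_{\alpha'})-\cH_e(w_\alpha)-\chi_{\alpha'}\cH_e(w_{\alpha'})
\]
on the part $T_e/4-1\leq s\leq T_e/2$ of each end $e$, and $0$ elsewhere. The identity is then immediate.

Where $s\geq T_e/4$, this expression vanishes if either $w_\alpha$ or $w_{\alpha'}$ does, so its local norm is $O(e^{-\gamma T_e})$. Where $s\leq T_e/4$, it vanishes if $w_{\alpha'}$ does, so its local norm is $O(e^{-3\gamma T_e/4})$. After multiplication by $e^{\gamma s}$, both are $O(e^{-\gamma T_e/2})$. The same bounds hold for the differential with respect to $(F,w)$.
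\end{proof}

\section{Perturbation of $S_R$}

\subsection{Mapping properties}

Let $\nu_\alpha$ be the normal of $\Sigma_\alpha$. Choose a nonzero smooth function $\varphi_\alpha\geq0$, supported in a part of the core where $A>0$. The matrix $\int\varphi_\alpha\,\nu_\alpha\otimes\nu_\alpha$ is then positive definite. Let $\pi$ be the orthogonal projection on $\cK^\perp$, where $\cK$ is computed at $y^0$.

\begin{proposition}\label{map}
(i) For each $\alpha$, the map
\[
(\dot x,\dot w,\omega)\longmapsto D\cH_\alpha(\dot x,0,\dot w)-\varphi_\alpha\ip{\omega}{\nu_\alpha}
\]
is an isomorphism from $\{\sum_e\dot x_e=0\}\times\cD^2\times\R^d$ onto $\cD^0$.

(ii) The map defined, for $y\in y^0+\cK^\perp$, by
\[
\Theta(y,F):=\Big(\big(y_{\alpha'}-y_\alpha-\mu_e\Phi_e(F_e)\big)_e\,,\ \pi\big(\textstyle\sum_eF_{\alpha,e}\big)_\alpha\Big)
\]
vanishes at $(y^0,F^0)$, and its differential there is invertible.
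\end{proposition}
\begin{proof}
The map in (i) has index $0$, by Proposition~\ref{moduli}. For an element of its kernel, the derivative of (\ref{bal}) gives $\int\varphi_\alpha\ip{\omega}{\nu_\alpha}\nu_\alpha=0$, hence $\omega=0$. Since the block is regular, $\dot x$ is a translation, and so $\dot x=0$. Nondegeneracy gives $\dot w=0$.

For (ii), we compute
\[
D\Phi_e=P'(\tau_e)\,a_e\otimes a_e+\frac{P(\tau_e)}{\tau_e}\,(I-a_e\otimes a_e).
\]
An element of the kernel of $D\Theta$ satisfies $\dot F_e=(\mu_eD\Phi_e)^{-1}\dot y_e$, and $\sum_e\ip{\dot F_e}{\dot y'_e}=0$ for all $\dot y'\in\cK^\perp$. The last sum is the bilinear form associated with $\cQ$, evaluated at $(\dot y,\dot y')$. Hence $\dot y=0$ and $\dot F=0$. The source and the target have the same dimension, so $D\Theta$ is invertible.
\end{proof}

\subsection{The nonlinear argument}

Recall that $M_k$ is the connected sum of $M$ with $k$ copies of $S^1\times S^{n-1}$.

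\begin{theorem}\label{th}
Let $X:M\to\R^{n+1}$ be a smooth immersion of a closed connected oriented manifold of dimension $n\geq2$. Let $K\neq M$ be a compact set, possibly empty, in a neighborhood of which $X$ is CMC. Let $\eps>0$ and $l\in{\mathbb N}$.

Then there are finitely many disjoint closed discs $B_j\subset M-K$, whose diameters and total volume are less than $\eps$, and an integer $k_0$, with the following property. For every $k\geq k_0$, the manifold $M':=M-\bigcup B_j$ is a domain of $M_k$, and there are infinitely many pairwise noncongruent CMC immersions $Y:M_k\to\R^{n+1}$ such that
\[
\|Y-X\|_{{\mathcal C}^1(M')}+\|Y-X\|_{{\mathcal C}^l(K)}<\eps .
\]
All the Jacobi fields of these immersions come from Killing fields. In particular, each of these hypersurfaces is isolated among closed CMC hypersurfaces, modulo rigid motions.
\end{theorem}
\begin{proof}
After a small perturbation away from $K$, we may assume that $H\not\equiv n$. Proposition~\ref{type1} gives the discs $B_j$ and a nondegenerate block whose weights are less than $\tau_0$ in absolute value. By (\ref{sob}), this block is as ${\mathcal C}^1$ close to $X$ on $M'$ as we wish. On a fixed neighborhood of $K$ it is a CMC normal graph over $X$, so it is also ${\mathcal C}^l$ close to $X$ on $K$.

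We make this block regular by Proposition~\ref{reg}, choosing $O$ far out on one end, hence away from $M'$. Proposition~\ref{net} then gives, for each large $k$, a network and blocks $\Sigma_\alpha$. These two steps change the immersion of $M'$ as little as we wish. We include $M'$ in the core of $\Sigma_o$. The hypersurface $S_R$ is the connected sum of $M$ and of spheres along a graph with $k$ independent cycles, and it is oriented. So it is diffeomorphic to $M_k$.

\medskip

We first solve, for all $\alpha$ simultaneously,
\begin{equation}\label{eq1}
\cH_\alpha(x_\alpha,F,w_\alpha)+\cR_\alpha(F,w)=\varphi_\alpha\ip{\omega_\alpha}{\nu_\alpha},\qquad \sum_e(x_{\alpha,e}-x_{\alpha,e}^0)=0 .
\end{equation}
By Proposition~\ref{map}~(i) and Lemma~\ref{err}, for $R$ large and $F$ in a fixed neighborhood of $F^0$, this system has a solution $(x,w,\omega)$ which depends smoothly on $F$. As $R\to\infty$, it converges in ${\mathcal C}^1$ to the solution of the system without the terms $\cR_\alpha$. Set
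\[
G_\alpha:=\frac1\sigma\int\varphi_\alpha\ip{\omega_\alpha}{\nu_\alpha}\,\nu,
\]
where $\nu$ and the measure are those of the perturbed hypersurface. Thus $G_\alpha$ is the image of $\omega_\alpha$ by a uniformly invertible matrix. By (\ref{bal}), as a function of $F$, it converges in ${\mathcal C}^1$ to $\sum_eF_{\alpha,e}$.

Next, we look for $F$ and $y\in y^0+\cK^\perp$ such that (\ref{match}) holds and $\pi G=0$. After division of (\ref{match}) by $R$, these equations converge in ${\mathcal C}^1$ to $\Theta(y,F)=0$. By Proposition~\ref{map}~(ii), for $R$ large they have a solution, at which their differential is invertible, and this solution tends to $(y^0,F^0)$. By Lemma~\ref{err}, the corresponding closed hypersurface satisfies
\[
n-H_{S_R}=\sum_\alpha\varphi_\alpha\ip{\omega_\alpha}{\nu_\alpha},\qquad G_\alpha=\Xi(y_\alpha^0),
\]
for some Killing field $\Xi$.

The points $y^0_\alpha$ affinely span $\R^d$, so the coefficients of $\Xi$ are $O(|G|)$. On the support of $\varphi_\alpha$, the Killing field $x\mapsto\Xi(x/R)$ is therefore equal to $G_\alpha+o(1)|G|$ as $R\to\infty$. Applying (\ref{bal}) to this field on the closed hypersurface $S_R$, we find
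\[
0=\sum_\alpha|G_\alpha|^2+o(1)\,|G|^2 .
\]
Hence $G=0$ and $\omega=0$, so that $S_R$ is CMC. After translation by $-Ry_o$, it converges to $\Sigma_o$ on the core as $R\to\infty$, and the convergence is smooth by elliptic regularity. This gives the required estimate. The diameter of $S_R$ tends to infinity, so we obtain infinitely many noncongruent hypersurfaces.

\medskip

It remains to study the Jacobi fields, for a fixed large $R$. Add a small term $f_\alpha\in\cD^0$ to the right hand side of the first equation in (\ref{eq1}). By the implicit function theorem, we can still solve (\ref{eq1}), (\ref{match}) and $\pi G=0$, smoothly in $f$. Differentiating at $f=0$, where $\omega=0$, we find for any $\dot f$ a function $u$ on $S_R$ such that
\[
\cL u=\sum_\alpha\chi_\alpha\dot f_\alpha+\sum_\alpha\varphi_\alpha\ip{\dot\omega_\alpha}{\nu_\alpha},\qquad \dot G\in\cK .
\]
The last condition confines $\dot\omega$ to a fixed space of dimension $\dim\cK=d(d+1)/2$. Every function in $L^p(S_R)$ has the form $\sum\chi_\alpha\dot f_\alpha$. So the range of $\cL$ has codimension at most $d(d+1)/2$ and, since $\cL$ is self-adjoint, its kernel has at most this dimension.

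On the other hand, suppose that the Killing field $x\mapsto\Xi(x/R)$ is tangent to $S_R$. The normals on the support of $\varphi_\alpha$ span $\R^d$, so $|\Xi(y_\alpha^0)|\leq o(1)\,\|\Xi\|$ for all $\alpha$, and hence $\Xi=0$. The Killing fields thus give $d(d+1)/2$ independent Jacobi fields, which span the kernel. By the implicit function theorem, the nearby CMC hypersurfaces lie in a manifold of this dimension, which must coincide locally with the orbit of $S_R$ under rigid motions.
\end{proof}

\begin{corollary}
Let $X$ be a CMC immersion of a connected noncompact $n$-manifold in $\R^{n+1}$, $n\geq2$, not necessarily complete. The restriction of $X$ to any compact domain is a smooth limit of restrictions of CMC immersions of closed connected manifolds.
\end{corollary}
\begin{proof}
Let $K$ be the compact domain, and let $\Omega$ be a compact connected smooth domain which contains $K$ in its interior. For small $t_0>0$, the map $(x,t)\mapsto X(x)-t\nu(x)$ is an immersion of $\Omega\times[0,t_0]$. Since $\del\Omega\neq\emptyset$, the boundary of this product, with its corners rounded, is a closed connected hypersurface. It agrees with $X$ near $K$, and Theorem~\ref{th} applies.
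\end{proof}

\begin{corollary}
Let $M$ be a closed connected manifold of dimension $n\geq2$. The following are equivalent:
\begin{itemize}
\item[(i)] $M$ is stably parallelizable.
\item[(ii)] $M_k$ has a CMC immersion in $\R^{n+1}$ for all large $k$.
\item[(iii)] $M_k$ has a CMC immersion in $\R^{n+1}$ for some $k$.
\end{itemize}
Moreover, if $n\geq4$, the free product of any finitely presented group with a free group of large enough rank is the fundamental group of a closed CMC hypersurface of $\R^{n+1}$.
\end{corollary}
\begin{proof}
By Hirsch's theorem \cite{Hir}, a stably parallelizable $n$-manifold immerses in $\R^{n+1}$. So (i) implies (ii) by Theorem~\ref{th}, and (ii) clearly implies (iii).

If (iii) holds, then $M_k$ is two-sided in $\R^{n+1}$ and therefore has a stable framing. This gives a stable framing of $M$ minus $2k$ discs. The obstructions in $\pi_{n-1}(SO)$ to extending it over the two discs at the feet of one handle are opposite. The total obstruction vanishes, and (i) follows.

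Finally, let $n\geq4$. A finite presentation complex embeds in $\R^{n+1}$ with codimension at least $3$. The boundary of a smooth regular neighborhood is then a closed connected hypersurface with the same fundamental group, and we apply Theorem~\ref{th} to it.
\end{proof}

By Alexandrov's theorem, the hypersurfaces of Theorem~\ref{th} cannot be embedded. When $n=2$, Hopf's theorem shows that the handles cannot be dispensed with. We have no bound on their number, and we do not know whether, for $n\geq3$, every stably parallelizable closed manifold has itself a CMC immersion in $\R^{n+1}$. The handles are also very long, so our result does not settle the more specific question of \cite{PR} about closed CMC surfaces in a thin neighborhood of a sphere.

\end{document}
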